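\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title{On commuting endomorphisms of $\C^k$ and $\PP^k$\\ of arbitrary degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

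\begin{abstract}
We describe the commuting pairs of holomorphic endomorphisms of $\PP^k$, in particular the polynomial ones, for every $k$ and all degrees at least $2$. In suitable linear coordinates such a pair is a product of homogeneous lifts of Latt\`es maps and of one further pair. The latter has a common iterate if the degrees are multiplicatively dependent, and is a finite quotient of a monomial pair otherwise.
\end{abstract}

\section{Introduction}

Let $f_1,f_2$ be holomorphic endomorphisms of $\PP^k$ of degrees $d_1,d_2\geq2$. We study the equation
\begin{equation}\label{comm}
f_1\circ f_2=f_2\circ f_1 .
\end{equation}
The classical problem is to find the solutions with no common iterate:
\begin{equation}\label{disj}
f_1^m\neq f_2^n\quad\text{for all } m,n\geq1 .
\end{equation}
We call the degrees \emph{dependent} if $d_1^m=d_2^n$ for some $m,n\geq 1$, and \emph{independent} otherwise.

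For $k=1$ the solutions of (\ref{comm})(\ref{disj}) are power maps, Chebyshev maps and Latt\`es maps, by the work of Fatou, Julia and Ritt; see \cite{Ritt,Eremenko}. Dinh \cite{Dinh} found the solutions among polynomial endomorphisms of $\C^2$ that extend to $\PP^2$. For independent degrees and any $k$, Dinh and Sibony \cite{DS} proved that $f_1,f_2$ are quotients of affine maps of $\C^k$. Ji, Song and Xie \cite{JSX} recently made this description algebraic and extended it to polarized endomorphisms, again for independent degrees. For dependent degrees, Kaufmann \cite{Kaufmann} settled the case $k=2$: the solutions are Latt\`es maps of $\PP^2$ or homogeneous lifts of Latt\`es maps of $\PP^1$. Related results concern skew products in dimension two \cite{NZ} and the centralizer of a general endomorphism \cite{Zhang}.

To our knowledge, the case of dependent degrees has remained open for every $k\geq3$, even for polynomial maps. The conclusion of \cite{DS} is false there (Example 3). We treat this case here, and the method applies to all degrees.

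Let $V$ be a complex vector space of dimension $k+1$. A \emph{homogeneous endomorphism} of $V$ is a homogeneous polynomial map $F:V\to V$ of degree at least $2$ with $F^{-1}(0)=\{0\}$. If $F_1,F_2$ lift a solution of (\ref{comm}) on $\PP(V)$, then $F_1\circ F_2$ and $F_2\circ F_1$ are proportional, and they become equal after $F_2$ is multiplied by a suitable constant. So it is enough to describe commuting homogeneous endomorphisms. There are three constructions.

\begin{example}
An endomorphism of $\PP^p$ is a \emph{Latt\`es map} if it lifts to an affine map of a compact complex torus $A$ through a finite Galois ramified covering $A\to\PP^p$. Let $V_1,\dots,V_r$ have dimension at least $2$. A homogeneous endomorphism $L$ of $V_1\oplus\dots\oplus V_r$ is of \emph{Latt\`es type} if its $j$-th component depends only on $x_{\sigma(j)}\in V_{\sigma(j)}$, for some permutation $\sigma$, and if $L^m$ induces a Latt\`es map on each $\PP(V_j)$ whenever $m\geq1$ and $\sigma^m=\mathrm{id}$.
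\end{example}

\begin{example}
Suppose that $V=Z/W$, where $Z$ is a normal affine toric variety and $W$ is a finite group, and that $H_1,H_2:V\to V$ lift to $Z$. The pair $(H_1,H_2)$ is of \emph{monomial type} if the two lifts and the elements of $W$ act on the open torus of $Z$ by maps $x\mapsto c\,\theta(x)$, with $\theta$ a group endomorphism. Power maps, Chebyshev maps and their symmetric products arise in this way.
\end{example}

\begin{example}
If $H_1,H_2$ commute, $L_1,L_2$ commute and $\deg H_i=\deg L_i$, then the products $H_i\times L_i$ commute. One may take $H_1=H_2$ arbitrary, and for $L_1,L_2$ commuting lifts of the Latt\`es maps given by multiplication by $1\pm2\sqrt{-1}$. This is how solutions of (\ref{comm})(\ref{disj}) on $\PP^3$ that are not critically finite were obtained in \cite[Exemple 1.4]{DS}.
\end{example}

Our main result says that these constructions give every solution.

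\begin{theorem}\label{main}
Let $F_1,F_2$ be commuting homogeneous endomorphisms of $V$. There is a linear decomposition $V=V_0\oplus V_1\oplus\dots\oplus V_r$, where $r=0$ and $V_0=0$ are allowed, in which
\[
F_i=H_i\times L_i\qquad(i=1,2).
\]
Here $L_1,L_2$ are commuting maps of Latt\`es type on $V_1\oplus\dots\oplus V_r$, and $H_1,H_2$ are commuting homogeneous endomorphisms of $V_0$ such that:
\begin{enumerate}
\item[(a)] if the degrees are dependent, then $H_1^m=H_2^n$ for some $m,n\geq1$;
\item[(b)] if the degrees are independent, then $(H_1,H_2)$ is of monomial type.
\end{enumerate}
\end{theorem}

Part (a) is the main point; for $k=2$ it gives Kaufmann's two families. Part (b) adds a linear splitting to the descriptions in \cite{DS,JSX}. We do not enumerate the Latt\`es maps or the toric quotients themselves. For polynomial maps, the setting of \cite{Dinh}, we obtain the following in every dimension.

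\begin{corollary}\label{poly}
Let $f_1,f_2$ be commuting polynomial endomorphisms of $\C^k$, of degrees at least $2$, that extend holomorphically to $\PP^k$. After an affine conjugacy, $\C^k=\C^l\times V_1\times\dots\times V_r$ and $f_i=h_i\times L_i$, where the $L_i$ are of Latt\`es type and the $h_i$ extend to $\PP^l$. If the degrees are dependent, $h_1$ and $h_2$ have a common iterate. Otherwise their homogenizations form a pair of monomial type.
\end{corollary}

For instance, a solution of (\ref{comm})(\ref{disj}) of this kind on $\C^3$ with dependent degrees consists either of homogeneous lifts of Latt\`es maps of $\PP^2$, or of maps $(h_i(z_1),L_i(z_2,z_3))$ with $L_i$ a homogeneous lift of a Latt\`es map of $\PP^1$.

\begin{corollary}\label{nolin}
Suppose that no iterate of $f_1$ has a totally invariant linear subspace other than $\emptyset$ and $\PP^k$. If (\ref{comm}) and (\ref{disj}) hold and the degrees are dependent, then $f_1$ and $f_2$ are Latt\`es maps.
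\end{corollary}

As in \cite{Eremenko,DS}, a commuting pair produces continuous local symmetries of the Green function. Our method is to determine all infinitesimal symmetries for a single endomorphism. Section 2 contains preliminaries. In Section 3 we show that the symmetries at a suitable point form a finite-dimensional Lie algebra. In Section 4 we continue its nilpotent part analytically and compute the monodromy; this part is then a sum $\fa\oplus\ft$ of two homogeneous pieces. The last two sections prove Theorem \ref{main}. When $\fa\neq0$, a factor of Latt\`es type splits off. When $\fa=0$, we obtain (a) or (b) with $V_0=V$.

\section{Some properties of Green functions and Poincar\'e maps}

In Sections 2--4, $k\geq1$, $F$ is a homogeneous endomorphism of $V$ of degree $d$, and $f$ is the induced map of $\PP(V)$. We replace $F$ by an iterate whenever this is convenient. Let $\pi:V\setminus\{0\}\to\PP(V)$ be the projection. The Green function $G=\lim d^{-m}\log\|F^m\|$ is continuous on $V\setminus\{0\}$, and
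\[
G\circ F=d\cdot G,\qquad G(\lambda x)=\log|\lambda|+G(x),\qquad G=\log\|\cdot\|+O(1).
\]
It is a potential of the Green current $T$. Put $\mu=T^k$ and $J=\operatorname{supp}\mu$. We use the following results.

\begin{enumerate}
\item[(A)] The measure $\mu$ is mixing and vanishes on pluripolar sets, $f^{-1}(J)=J$, and the repelling periodic points lying in $J$ are dense in $J$ \cite{BD1,DSbook}.
\item[(B)] For each $\varepsilon>0$ there is a nonempty Zariski open set $X_\varepsilon$ with the following property. If $y\in X_\varepsilon$, then $d^{-km}(f^m)^*\delta_y\to\mu$, and $y$ is the centre of a ball on which, for all large $m$, $f^m$ has at least $(1-\varepsilon)d^{km}$ inverse branches whose images have diameters tending uniformly to $0$ \cite[\S1.4]{DSbook}; see also \cite{BD2}.
\item[(C)] If $T$ is smooth and strictly positive on a nonempty open set, then $f$ is a Latt\`es map \cite{BL}.
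\item[(D)] Commuting homogeneous endomorphisms $F_1,F_2$ have the same Green function. If $y$ is a repelling periodic point of $f_1$, then some $f_2^m(y)$ is periodic for both maps and repelling for $f_1$ \cite[Proposition 3.3, Lemme 3.4]{DS}.
\end{enumerate}

A \emph{symmetry} over an open set $U\subset\PP(V)$ is a holomorphic vector field $\xi$ on $\pi^{-1}(U)$, invariant under homotheties, whose real local flow preserves $G$. The last condition means that $(\xi+\bar\xi)G=0$ as a distribution, so it passes to locally uniform limits. The germs of symmetries at $y\in\PP(V)$ form a real Lie algebra $\fg_y$.

The letter $F'$ will always denote a homogeneous endomorphism with Green function $G$; its degree is $d'$ and it induces $f'$. If $y$ is not critical for $f'$, then $F'_*:\fg_y\to\fg_{f'(y)}$ is an isomorphism.

\medskip
Let $a$ be a repelling fixed point of $f$, with multipliers $\lambda_1,\dots,\lambda_k$, and let $\hat a\in\pi^{-1}(a)$ be fixed by $F$. On $\C^{k+1}$, with coordinates $(z_1,\dots,z_k,w)$, give $z_j$ the \emph{weight} $\nu_j=\log|\lambda_j|/\log d>0$ and $w$ the weight $1$. Put $\delta_s(z,w)=(s^{\nu_1}z_1,\dots,s^{\nu_k}z_k,sw)$ for $s>0$. A polynomial map is \emph{graded} if it commutes with the $\delta_s$.

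There are a holomorphic map $\varphi:\C^{k+1}\to V\setminus\{0\}$, locally invertible at $0$, and a graded automorphism $\Lambda(z,w)=(\Lambda'(z),d\cdot w+h(z))$ such that
\[
\varphi(0)=\hat a,\qquad\varphi(z,w)=e^w\varphi(z,0),\qquad F\circ\varphi=\varphi\circ\Lambda .
\]
This is a form of the Poincar\'e map of \cite{DS}. To obtain it, take for $\Lambda'$ a Poincar\'e--Dulac normal form of $f$, and for $\varphi(z,0)$ a local section of $\pi$ through $\hat a$. Multiplying the section by $e^{v}$ adds $d\cdot v-v\circ\Lambda'$ to $h$. This removes all terms of $h$ of weight other than $1$: finitely many by linear algebra, and the remainder $h'$ by taking $v=\sum_{j\geq1}d^{j-1}h'\circ\Lambda'^{-j}$. The functional equation then extends $\varphi$ to $\C^{k+1}$. Put $u=G\circ\varphi$, so that $u\circ\Lambda=d\cdot u$ and $\|\varphi\|\leq Ce^{u}$.

A vector field has \emph{weight} $\nu$ if $\delta_{s*}\xi=s^\nu\xi$. Such a field lowers the weight of functions by $\nu$, and vanishes at $0$ if $\nu\leq0$. The weights of fields form a discrete set that is bounded above. The functions, or the fields, of weight $\nu$ form a finite-dimensional space, on which the eigenvalues of $\Lambda^*$, respectively $\Lambda_*$, have modulus $d^\nu$. Hence:
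\begin{enumerate}
\item[(E)] If a finite-dimensional space of germs at $0$ is stable under $\Lambda^*$, respectively $\Lambda_*$, and all eigenvalues on it have modulus $d^\nu$, then its elements have weight $\nu$.
\end{enumerate}
We regard $\fg=\fg_a$ as an algebra of germs of fields on $\C^{k+1}$ with coefficients independent of $w$. Let $\fg^\nu$ be its part of weight $\nu$, and put
\[
\fk=\fg^0,\qquad \fn=\bigoplus_{\nu>0}\fg^\nu .
\]
As $\fg^\nu$ is finite-dimensional and $\Lambda_*$-stable, its elements preserve $u$ on all of $\C^{k+1}$. The algebra $\fn$ is finite-dimensional and nilpotent. Its complex span $\fn_\C$ generates a unipotent group $N_\C$ of polynomial automorphisms.

Let $\cK$ be the Lie group of graded automorphisms of the form $\sigma(z,w)=(\sigma'(z),\tau w+b(z))$, with $\tau=\tau(\sigma)>0$ and $u\circ\sigma=\tau u$. The kernel $K$ of $\tau$ has Lie algebra $\fk$ and acts on each $\fg^\nu$.

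\begin{lemma}\label{compact}
The homomorphism $\tau:\cK\to\R_{>0}$ is proper; in particular $K$ is compact. If $\eta\in\fg^\nu$ with $\nu\neq0$ vanishes at $0$ and has a complete real flow, then $\eta=0$. In particular $\xi\mapsto\xi(0)$ is injective on $\fn$.
\end{lemma}
\begin{proof}
Consider holomorphic self-maps $\sigma$ of $\C^{k+1}$ with $\sigma(0)=0$ and $u\circ\sigma=\tau u$, where $\tau$ stays bounded. The maps $\varphi\circ\sigma$ are locally uniformly bounded, because $\|\varphi\circ\sigma\|\leq Ce^{\tau u}$. So the jets of $\sigma$ at $0$ of any given order are bounded. Applied to $\sigma$ and $\sigma^{-1}$, this gives properness. The field $\eta$ shifts weights, so it acts nilpotently on each space of jets of functions at $0$. The jets of its flow are therefore polynomial in time. They are bounded, hence constant.
\end{proof}

\begin{lemma}\label{graded}
The components of each weight of an element of $\fg$ belong to $\fg$.
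\end{lemma}
\begin{proof}
By induction it suffices to treat the component $\xi_\nu$ of largest weight of $\xi\in\fg$. The graded automorphism $\delta_d^{-1}\Lambda$ has eigenvalues of modulus $1$, so the coefficients of its positive and negative powers grow polynomially. Hence $\Lambda_*^m(\xi-\xi_\nu)=O(d^{m\nu'})$ on compact sets, for some $\nu'<\nu$.

Suppose that $\xi_\nu\notin\fg^\nu$. Fix a Euclidean norm on the fields of weight $\nu$, and let $\eta_m$ be the orthogonal projection of $\Lambda_*^m\xi_\nu$ on $\fg^\nu$. The eigenvalues of $\Lambda_*$ on the quotient by $\fg^\nu$ have modulus $d^\nu$, so $r_m=\|\Lambda_*^m\xi_\nu-\eta_m\|\geq m^{-C}d^{m\nu}$ for large $m$. A subsequence of the symmetries $(\Lambda^m_*\xi-\eta_m)/r_m$ thus converges to a unit vector of weight $\nu$ orthogonal to $\fg^\nu$. This limit is a symmetry, which is absurd.
\end{proof}

\begin{lemma}\label{good}
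After passing to an iterate, there is a repelling fixed point $a\in J$ such that the set
\[
S=\{x:\ f^m(x)=a\text{ and $f^m$ is unramified at $x$, for some }m\geq0\}
\]
is dense in $J$.
\end{lemma}
\begin{proof}
By (A) we can take $a\in J\cap X_{1/2}$. Then $S\subset J$ and $f(\overline S)\subset\overline S$, and (B) gives $\mu(\overline S)\geq1/2$. By ergodicity $\mu(\overline S)=1$.
\end{proof}

Call a path \emph{good} if it avoids the critical values of all $f^m$ and if the mean length of its $d^{km}$ lifts by $f^m$ tends to $0$. The next lemma is a version of the length--area argument of \cite{BD2}.

\begin{lemma}\label{length}
In an affine chart of $\PP(V)$, the segment $[y,y']$ is good for Lebesgue almost every $(y,y')$.
\end{lemma}
\begin{proof}
The critical values form a countable union of sets of real codimension $2$, which almost every segment avoids. Let $e_m(y)$ be the mean of $\|Df^m(x)^{-1}\|^2$ over $x\in f^{-m}(y)$, in the Fubini--Study metric $\omega_{\rm FS}$. Then
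\[
\int e_m\,\omega_{\rm FS}^k\leq Cd^{-km}\int f^m_*\omega_{\rm FS}\wedge\omega_{\rm FS}^{k-1}=Cd^{-m}.
\]
So $\sum_m\sqrt{e_m}$ is integrable, and hence integrable on almost every segment. The mean length of the lifts of a segment is at most the integral of $\sqrt{e_m}$ along it.
\end{proof}

\section{Germs of symmetries}

From now on $a$ is the point given by Lemma \ref{good}. Fix balls $U\Subset U'$ centred at $a$ such that $z$ is a coordinate on $U'$ and $\mu(\partial U)=0$. The following proposition plays the role that Levin's finiteness theorem \cite{Levin} has in dimension one.

\begin{proposition}\label{finite}
We have $\fg=\fk\oplus\fn$, and $\fk$ acts faithfully on $\fn$. For every $y\in J\cap U'$ we have $\fg_y=\fg$, and $\fn$ is the set of $\ad$-nilpotent elements of $\fg_y$.
\end{proposition}
\begin{proof}
\emph{Step 1: the orbits of $N_\C$ have constant dimension, and every $\eta\in\fg^\nu$ is tangent to them.}
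By Lemma \ref{graded}, the values at $0$ of $\fg$ and of $\fn$ span the same complex space. Choose $\xi_1,\dots,\xi_\ell\in\fn$, each of pure weight, whose values at $0$ form a basis of it. The polyvector $\xi_1\wedge\dots\wedge\xi_\ell$ has pure weight and does not vanish at $0$, so it vanishes nowhere. If $y\in S$, an iterate of $F$ identifies $\fg_y$ with $\fg$, so the values of $\fg_y$ at a point above $y$ span a space of dimension $\ell$. Thus $\eta\wedge\xi_1\wedge\dots\wedge\xi_\ell$ vanishes above $S\cap U'$, hence above $J\cap U'$. By (A) it vanishes identically.

\emph{Step 2: $\fk$ acts faithfully on $\fn$.}
Let $\kappa\in\fk$ commute with $\fn$, and let $x\in\C^{k+1}$. Choose $\xi\in\fn_\C$ with $\xi(x)=\kappa(x)$. Then $\exp(t\kappa)x=\exp(t\xi)x$. The left side is bounded for real $t$ and the right side is polynomial in $t$. So $\kappa(x)=0$.

\smallskip
Suppose now that $\fg$ has a negative weight. Let $-\omega$ be the one closest to $0$, and take $0\neq\eta\in\fg^{-\omega}$. Steps 3--5 lead to a contradiction. Step 3 is a form of the vanishing of the prolongation of a sub-Riemannian symbol \cite{Morimoto}.

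\emph{Step 3: $[[\eta,\xi],\xi']=0$ for $\xi,\xi'\in\fg^\omega$.}
Let $\fm\subset\fn$ be the subalgebra generated by $\fg^\omega$. By Lemma \ref{compact} we can identify the group $\exp\fm$ with its orbit $M$ through $0$. A $K$-invariant scalar product on $\fg^\omega$ defines a left-invariant sub-Riemannian structure on $M$, given by a section $Q$ of $\operatorname{Sym}^2TM$. Its Carnot--Carath\'eodory distance is finite, defines the topology of $M$, and has compact closed balls. The $\delta_s$ act on $M$ by similarities. The fields of $\fk+\fm$ are tangent to $M$ and preserve $Q$.

Since $[\eta,\fg^\omega]\subset\fk$, we have $g^*\eta\in\eta+\fk+\fm$ for all $g\in\exp\fm$. As $\eta(0)=0$, it follows that $\eta$ is tangent to $M$. The linear part of $\eta$ at $0$ kills the values of $\fg^\omega$, because the fields of $\fk$ vanish at $0$. So the Lie derivative of $Q$ along $\eta$ vanishes at $0$. The same holds for every $g^*\eta$, and therefore $\eta$ preserves $Q$ on all of $M$.

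The local flow of $\eta$ fixes $0$ and preserves the lengths of horizontal curves starting at $0$, so it keeps each such curve in a compact ball. It is therefore complete on $M$ and consists of isometries fixing $0$. By Ascoli's theorem its closure is a compact metrizable abelian group. The characters of this group restrict on the flow to functions $e^{i\beta t}$, with $\beta$ in a countable set. Conjugation by $\delta_s$ shows that this set is stable under multiplication by $s^\omega$ for all $s>0$. So it is $\{0\}$, and $\eta$ vanishes on $M$. Then $[[\eta,\xi],\xi']$ vanishes on $M$ too. It lies in $\fn$, so it is zero.

\emph{Step 4: $[\eta,\fg^\omega]=0$.}
Suppose that $\kappa=[\eta,\xi]\neq0$ with $\xi\in\fg^\omega$. By Step 3, $\kappa$ commutes with $\fg^\omega$. Averaging $\eta$ over the closure of $\exp(\R\kappa)$ in $K$ gives $\eta_0\in\fg^{-\omega}$ with $[\eta_0,\xi]=\kappa$ and $[\eta_0,\kappa]=0$.

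The operator $\ad\kappa$ is semisimple. By Step 2 it has an eigenvalue $\lambda\neq0$ on $\fg^\nu\otimes_\R\C$ for some $\nu>0$. Take $\nu$ maximal for this $\lambda$, and let $v$ be an eigenvector. Put $A=\ad\xi$ and $B=\ad\eta_0$. Then $Av=0$ and $AB^jv=-j\lambda B^{j-1}v$, so $B^jv\neq0$ for all $j\geq0$. Thus $\lambda$ is an eigenvalue of $\ad\kappa$ on every $\fg^{\nu-j\omega}\otimes_\R\C$. Since $\fg$ has no weight in $(-\omega,0)$, one of the numbers $\nu-j\omega$ equals $\omega$. This contradicts Step 3.

\emph{Step 5: $\eta=0$.}
By Step 4 and the choice of $\omega$, we have $[\eta,\fn]\subset\fn$. Fix $x\in\C^{k+1}$. By Step 1, $\eta=\xi+\eta'$ with $\xi\in\fn_\C$ and $\eta'(x)=0$. In the simply connected group with Lie algebra $\fn_\C\oplus\C\eta$, write $\exp(t\eta)=g(t)\exp(t\eta')$ with $g:\C\to N_\C$ holomorphic. The entire curve $t\mapsto g(t)x$ is a trajectory of $\eta$ for small $t$, hence for all $t$. So $\eta$ is complete, and Lemma \ref{compact} gives the contradiction $\eta=0$.

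\smallskip
Lemma \ref{graded} now shows that $\fg=\fk\oplus\fn$. If $\kappa+\xi$ is $\ad$-nilpotent, with $\kappa\in\fk$ and $\xi\in\fn$, then so is its part $\kappa$ of weight $0$. Being also semisimple, $\ad\kappa$ is zero, and $\kappa=0$ by Step 2. Finally let $y\in J\cap U'$. Clearly $\fg\subset\fg_y$. Finitely many independent elements of $\fg_y$ give independent germs at a nearby point of $S$, so $\dim\fg_y\leq\dim\fg$.
\end{proof}

\section{Analytic continuation and monodromy}

\begin{proposition}\label{system}
There are a nonempty Zariski open set $X\subset\PP(V)$ and a local system $\cN$ of Lie algebras of symmetries on $X$ with the following properties.
\begin{enumerate}
\item[(i)] Near each point of $X$, $\cN$ is the image of $\fn$ under some $F^m$, taken over an open subset of $U$ on which $f^m$ is injective.
\item[(ii)] $\cN=\fn$ over $U\cap X$. Moreover $F'_*\cN_y=\cN_{f'(y)}$ whenever $y,f'(y)\in X$ and $y$ is not critical for $f'$.
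\item[(iii)] The monodromy group $\Gamma$ of $\cN$ is virtually solvable.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\mu_0=\mu(U)>0$ and $X=X_{\mu_0/8}$. The \emph{size} of a set of preimages, lifts or inverse branches of order $m$ will mean its cardinality divided by $d^{km}$. For $y\in X$, the set $f^{-m}(y)\cap U$ has size $\mu_0+o(1)$, multiplicities included. Since $\mu(\partial U)=0$, we also have:
\begin{enumerate}
\item[$(*)$] The lifts of a good path from $y$ that start in $U$ and leave $U$ have size $o(1)$. The same holds for the branches in (B), on a ball containing $y$, that send $y$ but not the whole ball into $U$.
\end{enumerate}

A point $x\in f^{-m}(y)\cap U'$ at which $f^m$ is unramified \emph{induces} a subalgebra $F^m_*\fn$ of $\fg_y$. If two such points induce the same subalgebra, this remains true as they move along lifts of a path, as long as they stay unramified and in $U'$. Call $y\in X$ \emph{coherent} if one subalgebra, independent of $m$, is induced by a subset of $f^{-m}(y)\cap U$ of size at least $3\mu_0/4-o(1)$.

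Let $B_0\subset X$ be a ball as in (B), centred at a point $y_0\in J$. For large $m$, the branches whose images meet $U$ have images in $U'$. By Proposition \ref{finite} they all induce at $y_0$ the set of $\ad$-nilpotent elements of $\fg_{y_0}$. So they induce the same algebra on $B_0$, and every point of $B_0$ is coherent. By Lemma \ref{length} there is $y_1\in B_0$ such that almost every segment from $y_1$ is good. By $(*)$, almost every point of $X$ is coherent.

Now let $B\subset X$ be any ball as in (B). It contains a coherent point. Hence a set of branches $B\to U$ of size at least $5\mu_0/8-o(1)$ induces one algebra $\cN_B$ on $B$. At each point of $B$, this algebra is induced by more than half of the preimages lying in $U$. So the $\cN_B$ agree on overlaps, and they define a local system satisfying (i).

For $y\in J\cap X$, (i) and Proposition \ref{finite} show that $\cN_y$ is the set of $\ad$-nilpotent elements of $\fg_y$. The identities in (ii) therefore hold at points of $J$. They concern connected open sets that meet $J$, so they hold everywhere by analytic continuation.

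For (iii), let $A_m$ be the set of points of $f^{-m}(y_1)\cap U$ that induce $\cN_{y_1}$. Its size is bounded below. Each of its points gives an isomorphism $F^m_*:\fn\to\cN_{y_1}$. Let $p_m$ be the image, in the set of such isomorphisms, of the uniform probability on $A_m$. By Lemma \ref{length}, every element of $\pi_1(X,y_1)$ is represented by a good polygonal loop $\gamma$. By $(*)$, lifting $\gamma$ maps $A_m$, minus a set of size $o(1)$, injectively into $A_m$. It composes the associated isomorphism with the monodromy $\rho(\gamma)$. Hence $\|\rho(\gamma)p_m-p_m\|_{\ell^1}\to0$. Since $\Gamma$ acts freely on the set of isomorphisms, Reiter's criterion shows that $\Gamma$ is amenable. A finitely generated linear group with no free subgroup of rank $2$ is virtually solvable \cite{Tits}.
\end{proof}

Let $\overline\Gamma$ be the Zariski closure of $\Gamma$ in $GL(\fn\otimes_\R\C)$. Its identity component $\overline\Gamma^0$ is solvable. Put $W=\overline\Gamma/\overline\Gamma^0$, let $Y^0\to X$ be the corresponding Galois covering, and extend it to a finite morphism $q:Y\to\PP(V)$ with $Y$ normal. We write $\cN$ also for the pull-back of $\cN$ to $Y^0$. Put
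\[
\cL=q^*\mathcal O(1),\qquad R=\bigoplus_{m\geq0}R_m,\quad R_m=H^0(Y,\cL^m),\qquad \widehat Y=Y\times_{\PP(V)}(V\setminus\{0\}).
\]
Then $\widehat Y$ is the cone $\operatorname{Spec}R$ minus its vertex, $R^W=\C[V]$, and sections of $\cN$ are vector fields on open subsets of $\widehat Y$. Let $\overline Y\to Y$ be a projective resolution that is an isomorphism over the smooth locus.

By (ii), for each $F'$ there is $A\in GL(\fn)$ such that $\rho(f'_*\gamma)=A\rho(\gamma)A^{-1}$ for all loops $\gamma$ in a small enough Zariski open set. These loops generate $\pi_1(X)$, so $A\Gamma A^{-1}\subset\Gamma$. Thus $A$ normalizes $\overline\Gamma$ and induces an automorphism of $W$. It follows that $f'$ lifts to a finite endomorphism of $Y$, equivariant with respect to an automorphism of $W$, and that $F'$ lifts to $\operatorname{Spec}R$.

The covering $q$ is trivial over $U$. Fix $\tilde a\in q^{-1}(a)$ and identify the stalks of $\cN$ near $\tilde a$ with $\fn$. We choose the lift of $f$ that fixes $\tilde a$, and keep the letters $f,F$ for the lifts. After passing to an iterate, they commute with $W$. For loops in a small enough Zariski open subset of $Y^0$, based near $\tilde a$, we have
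\begin{equation}\label{rho}
\rho(f_*\gamma)=\Lambda_*\,\rho(\gamma)\,\Lambda_*^{-1}.
\end{equation}

Let $\cH$ be the union of the spaces $H^1(Y',\C)$ over all nonempty Zariski open sets $Y'\subset Y^0$. It contains $H^1(\overline Y,\C)$, and $f^*$ acts on it. The first part of the next proof is Serre's argument \cite{Serre}.

\begin{lemma}\label{H1}
Let $H\subset\cH$ be finite-dimensional and $f^*$-stable. The eigenvalues of $f^*$ on $H$ have modulus $\sqrt d$ or $d$. If none has modulus $d$, then $H\subset H^1(\overline Y,\C)$.
\end{lemma}
\begin{proof}
On holomorphic $1$-forms of $\overline Y$, the Hermitian form $\int i\alpha\wedge\bar\alpha\wedge q^*\omega_{\rm FS}^{k-1}$ is positive definite. Since $f$ has topological degree $d^k$ and $f^*\cL=\cL^d$, the map $f^*$ multiplies this form by $d$. By the Hodge decomposition, the eigenvalues on $H^1(\overline Y,\C)$ have modulus $\sqrt d$.

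Taking residues along the prime divisors of $Y$ gives a map from $\cH$ to the Weil divisors of $Y$ with complex coefficients, and this map commutes with $f^*$. Its kernel is $H^1(\overline Y,\C)$. Indeed, for a rational class in the kernel, the residue divisor on $\overline Y$ is exceptional and cohomologically trivial, and so vanishes by the negativity lemma \cite[Lemma 3.39]{KM}.

It remains to consider a divisor $D\neq0$ with $f^*D=\lambda D$. Its support is totally invariant. So for some $m\geq1$, each component $E$ satisfies $(f^m)^*E=eE$ with $e$ an integer. Intersecting with $\cL^{k-1}$ gives $e=d^m$. Hence $|\lambda|=d$.
\end{proof}

Let $\ft\subset\fn$ be the algebra of global sections of $\cN$ on $Y^0$.

\begin{lemma}\label{extend}
Let $O\subset\overline Y$ be open, let $\xi$ be a section of $\cN$ over $O\cap Y^0$, and let $h\in R_m$. Then $\xi h$ extends to a holomorphic section of $\cL^m$ over $O$. The algebra $\ft$ is abelian, and acts on each $R_m$ diagonalizably, with imaginary eigenvalues.
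\end{lemma}
\begin{proof}
Lift the germ of $\varphi$ to $\widehat Y$ above $\tilde a$, and extend the lift by the functional equation to $\hat\varphi:\C^{k+1}\to\widehat Y$. By Proposition \ref{system}(i), $\xi$ is locally the image of some $\xi'\in\fn$ under a local biholomorphism $s\hat\varphi$, with $s\in W$. The maps
\[
\Phi_t=s\hat\varphi\circ\exp(t\xi')\circ(s\hat\varphi)^{-1}
\]
are defined for all $t\in\C$, and give the flow of $\xi$ for small $t$. So they glue to maps from the part of $\widehat Y$ above $O\cap Y^0$ into $\widehat Y$. These commute with homotheties, and preserve $G$ when $t$ is real. For real $t$ we get $|h\circ\Phi_t|\leq Ce^{mG}$, with $C$ independent of $t$. By Riemann's theorem $h\circ\Phi_t$ extends to $O$. As $t\to0$, $(h\circ\Phi_t-h)/t$ converges to $\xi h$ locally uniformly on $O\cap Y^0$, and hence on $O$ by the maximum principle.

For $\xi\in\ft$, take $O=\overline Y$. Then $\xi$ preserves $R_m$ and generates a bounded real one-parameter group on it. So $\xi$ is diagonalizable with imaginary eigenvalues. The action on $R$ is faithful, so $\ad\xi$ is semisimple on $\ft$. It is also nilpotent, hence zero.
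\end{proof}

Let $\Delta\subset\ft^*$ be the convex hull of the points $\chi/m$ for which there is $0\neq h\in R_m$, $m\geq1$, with $\xi h=i\chi(\xi)h$ for all $\xi\in\ft$. It is a polytope because $R$ is finitely generated. It spans $\ft^*$ because the action is faithful.

\begin{lemma}\label{polytope}
Let $\theta$ be the automorphism of $\ft$ induced by a lift of $F'$. The transpose of $\theta/d'$ permutes the vertices of $\Delta$. The same holds with $R$ replaced by $\C[V]$, and $\ft$ by any subalgebra $\fs$ of $\ft^W$ that is stable under $F'_*$.
\end{lemma}
\begin{proof}
If $h$ has degree $m$ and character $\chi$, then $h\circ F'$ has degree $d'm$ and character $\chi\circ\theta$. So the transpose of $\theta/d'$ maps $\Delta$ into $\Delta$. Since $F'$ is finite, $h$ satisfies an equation $h^n+\sum_{j\geq1}(r_j\circ F')h^{n-j}=0$. Keeping only the terms with the degree and character of $h^n$, we find a nonzero eigenvector $r_j$ such that $r_j\circ F'$ has degree $jm$ and character $j\chi$. So the map is onto $\Delta$. The proof for $\C[V]$ is identical.
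\end{proof}

In particular, after passing to an iterate, $\Lambda_*$ is multiplication by $d$ on $\ft$. Put $\fa=\fg^{1/2}$.

\begin{proposition}\label{weights}
We have $\ft=\fg^1$ and $\fn=\fa\oplus\ft$; in particular $\ft$ is central in $\fn$. The monodromy of $\xi\in\fa$ on $Y^0$ is $\rho(\gamma)\xi=\xi+c_\xi(\gamma)$, where $\xi\mapsto c_\xi$ is an injective map $\fa\to H^1(\overline Y,\ft)$ satisfying $f^*c_{\Lambda_*\xi}=d\cdot c_\xi$.
\end{proposition}
\begin{proof}
The representation of $\pi_1(Y^0)$ on $\fn\otimes_\R\C$ is triangularizable. By (\ref{rho}), $f^*$ permutes its diagonal characters. Composing them with a homomorphism $\C^*\to\mathbb Q$ gives finitely many classes in $\cH$, permuted by $f^*$. These classes vanish by Lemma \ref{H1}. So the characters take values in roots of unity, and have finite image. They are trivial because $\overline\Gamma^0$ is connected. Thus the monodromy on $Y^0$ is unipotent.

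Put $\fn_0=0$, and let $\fn_{j+1}/\fn_j$ be the space of monodromy invariants in $\fn/\fn_j$. This filtration is $\Lambda_*$-stable and exhausts $\fn$, and $\fn_1=\ft$. For $j\geq1$, the formula $c_\xi(\gamma)=\rho(\gamma)\xi-\xi$ defines an injection
\[
\fn_{j+1}/\fn_j\longrightarrow H^1(Y^0,\R)\otimes(\fn_j/\fn_{j-1}),\qquad f^*c_{\Lambda_*\xi}=\Lambda_*\circ c_\xi .
\]
So each eigenvalue of $\Lambda_*$ on $\fn_{j+1}/\fn_j$ is an eigenvalue on $\fn_j/\fn_{j-1}$ divided by an eigenvalue of $f^*$. Recall that all eigenvalues of $\Lambda_*$ on $\fn$ have modulus greater than $1$.

For $j=1$, the components of the $c_\xi$ span an $f^*$-stable space whose eigenvalues have the form $d/\lambda$ with $|\lambda|>1$. By Lemma \ref{H1} this space lies in $H^1(\overline Y,\C)$, and the eigenvalues on $\fn_2/\fn_1$ have modulus $\sqrt d$. The eigenvalues on $\fn_3/\fn_2$ would then have modulus at most $1$. Hence $\fn=\fn_2$, and the statement follows by comparing moduli with weights.
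\end{proof}

\section{Proof of Theorem \ref{main}: first case}

We argue by induction on $\dim V$. If $\dim V=1$, the pair is of monomial type. If in addition the degrees are dependent, suitable iterates can be written $x^d$ and $\zeta x^d$ with $\zeta^{d-1}=1$, and these have the same $(d-1)$-th iterate.

Let $\dim V\geq2$, and apply Sections 2--4 to an iterate $F$ of $F_1$. By (D), $F_1$ and $F_2$ both have Green function $G$. In this section we suppose that $\fa\neq0$ and prove the following proposition. Theorem \ref{main} then follows from the induction hypothesis applied to $V_0$.

\begin{proposition}\label{split}
If $\fa\neq0$, there is a decomposition $V=V_0\oplus V_1\oplus\dots\oplus V_r$ with $r\geq1$ in which every homogeneous endomorphism with Green function $G$ is the product of a homogeneous endomorphism of $V_0$ and of a map of Latt\`es type on $V_1\oplus\dots\oplus V_r$.
\end{proposition}

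Let $\cA$ be the space of holomorphic $1$-forms on $\overline Y$. By the proof of Lemma \ref{H1} and by (E), the primitive of $\alpha\in\cA$ that vanishes at $\tilde a$ has weight $1/2$. Hence $\alpha$ vanishes on $\ft$, and $\alpha(\xi)$ is a constant for $\xi\in\fa$.

Put $\ft_\C=\ft\otimes_\R\C$; by Lemma \ref{extend} this is a space of vector fields. For $\xi\in\fa$, let $\alpha_\xi\in\cA\otimes\ft_\C$ be the unique form whose periods have real part $c_\xi$. Let $v_\xi$ be its primitive vanishing at $\tilde a$. This is a multivalued function with values in $\ft_\C$. We also regard it as a vector field, namely a combination of fields of $\ft$ with holomorphic coefficients. Define
\[
I\xi=i(\xi-v_\xi).
\]

\begin{lemma}\label{complex}
The map $I$ is a complex structure on $\fa$ that commutes with $\Lambda_*$. For $\xi,\zeta\in\fa$,
\begin{equation}\label{bracket}
\alpha_{I\xi}=-i\alpha_\xi,\qquad\alpha_\xi(\zeta)=[\zeta,\xi]+i[\zeta,I\xi].
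\end{equation}
If $\xi\neq0$, then $\alpha_\xi(\xi)=i[\xi,I\xi]\neq0$.
\end{lemma}
\begin{proof}
Proposition \ref{weights} gives $v_{\Lambda_*\xi}\circ f=d\cdot v_\xi$ near $\tilde a$. Since $\Lambda_*=d$ on $\ft$, we get $\Lambda_*I\xi=I\Lambda_*\xi$. Continuation along a loop $\gamma$ adds to $I\xi$ the element $\operatorname{Im}\int_\gamma\alpha_\xi$ of $\ft$.

We show that $I\xi$ is a symmetry. Let $(h_j)$ be a basis of $R_1$ made of eigenvectors of $\ft$. The $h_j$ have no common zero on $\widehat Y$. Put $\psi=\frac12\log\sum|h_j|^2$. Then $\psi-G$ is bounded, so $d^{-m}\psi\circ F^m\to G$ uniformly. Consider
\[
\beta_\xi=(I\xi+\overline{I\xi})\psi=\frac{\operatorname{Re}\sum\bar h_j\,(I\xi)h_j}{\sum|h_j|^2}.
\]
This function is single-valued on $Y^0$, because $\ft$ preserves $\psi$. By Proposition \ref{weights}, $\cN$ extends to a local system on $\overline Y$. So Lemma \ref{extend} applies on every small ball of $\overline Y$, and $\beta_\xi$ extends continuously to the compact manifold $\overline Y$. Hence $|\beta_\xi|\leq C\|\xi\|$. The identity
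\[
(I\xi+\overline{I\xi})(d^{-m}\psi\circ F^m)=d^{-m}\beta_{\Lambda_*^m\xi}\circ f^m
\]
holds near $\tilde a$. By real-analytic continuation it holds on $O\cap f^{-m}(Y^0)$, where $O$ is a ball about $\tilde a$ independent of $m$. As $\|\Lambda^m_*\xi\|=o(d^m)$, the left side tends to $0$ uniformly on $O$. So $I\xi\in\fg$, and $I\xi\in\fa$ by (E).

The monodromy of $I\xi$ computed above gives $\alpha_{I\xi}=-i\alpha_\xi$, and then $I^2=-1$. Since $v_\xi=\xi+iI\xi$ and $\ft$ is central, we have $\alpha_\xi(\zeta)=[\zeta,v_\xi]$, which is the second formula in (\ref{bracket}).

Suppose that $[\xi,I\xi]=0$. Then $v_\xi$ commutes with $\xi$ and vanishes at $0$. So $\exp((s+it)\xi)0=\exp(s\xi+tI\xi)0$ for real $s,t$. The function $u$ is constant on this entire curve, so $\varphi$ is bounded, hence constant, on it. Thus $\xi(0)=0$ and $\xi=0$.
\end{proof}

From now on $\fa$ is a complex vector space. The group $W$ acts on $\cA$, on $\ft$, and on $\fa\simeq H^0(Y^0,\cN/\ft)$. The injection $\xi\mapsto\alpha_\xi$ is equivariant and antilinear, so $W$ acts complex linearly on $\fa$. By Lemma \ref{complex}, the pairing $\alpha(\xi)$ embeds $\fa$ equivariantly in $\cA^*$. Also $\cA^W=0$, since an invariant form descends to a holomorphic $1$-form on $\PP(V)$. Hence $\fa^W=0$.

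Call $s\in W\setminus\{1\}$ a \emph{reflection} if it fixes a prime divisor $E\subset Y$ pointwise. Reflections generate $W$, because $\PP(V)$ minus an algebraic set of codimension at least $2$ is simply connected. Let $\widehat E\subset\widehat Y$ be the preimage of $E$. At a general point of $\widehat E$ there are coordinates in which $s(x)=(\epsilon x_1,x_2,\dots,x_{k+1})$, with $\epsilon$ a root of unity. The fields of $\cN$ are holomorphic there by Lemma \ref{extend}.

\begin{lemma}\label{refl}
Let $s$ be a reflection. If $s$ acts nontrivially on $\cA$, it acts trivially on $\ft$. If $s$ acts nontrivially on $\fa$, then $(1-s^*)\cA$ is a line, spanned by a form that does not vanish at a general point of $E$.
\end{lemma}
\begin{proof}
The local primitives of the forms in $(1-s^*)\cA$ are constant on $\widehat E$. If this space is nonzero, $\widehat E$ is locally a level set of a nonconstant function killed by $\ft$. So each $t\in\ft$ is tangent to $\widehat E$. In the above coordinates,
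\[
t-s_*t=O(x_1^2)\,\partial_1+\sum_{l\geq2}O(x_1)\,\partial_l .
\]
This field vanishes on $\widehat E$ with nilpotent linear part, so it acts nilpotently on jets of functions at a general point of $\widehat E$. It belongs to $\ft$, so it acts diagonalizably on $R$. Hence it is zero.

If $s$ acts nontrivially on $\fa$, there are $\alpha\in(1-s^*)\cA$ and $\xi\in\fa$ with $\alpha(\xi)=1$. Then $\xi$ is transverse to $\widehat E$. If $\alpha'\in(1-s^*)\cA$ and $\alpha'(\xi)=0$, a primitive of $\alpha'$ is constant on $\widehat E$ and along $\xi$. So $\alpha'=0$.
\end{proof}

Write $\fa=\fa_1\oplus\dots\oplus\fa_r$, with each $\fa_j$ irreducible under $W$. Since $\fa^W=0$, some reflection acts nontrivially on $\fa_j$. By Lemma \ref{refl}, $\cA$ then contains exactly one copy $\cA_j$ of $\fa_j^*$. In particular the $\fa_j$ are pairwise non-isomorphic, and so they are $\Lambda_*$-stable. The space $\cA_j$ is dual to $\fa_j$ and annihilates the other $\fa_l$.

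\begin{lemma}\label{blocks}
There are nonzero elements $t_j\in\ft^W$, spanning $[\fn,\fn]$, such that $\fa_j\oplus\R t_j$ is the stalk at $\tilde a$ of a $W$-invariant local subsystem $\cN_j\subset\cN$.
\end{lemma}
\begin{proof}
A reflection acting nontrivially on $\ft$ acts trivially on $\cA$, and hence on $\fa$. By equivariance it fixes the values of every $\alpha_\xi$. So $\alpha_\xi\in\cA\otimes\ft_\C^W$. The conjugate of the representation $\fa_j$ is $\fa_j^*$, which has multiplicity one in $\cA$. By Schur's lemma there is $t_j\in\ft^W_\C$ such that $\alpha_\xi\in\cA_j\otimes t_j$ for all $\xi\in\fa_j$. The line $\C t_j$ contains the nonzero element $[\xi,I\xi]$ of $\ft$, so we can take $t_j\in\ft^W$. By (\ref{bracket}), the $t_j$ span $[\fn,\fn]$.

For $\xi\in\fa_j$, the class $c_\xi$ has values in $\R t_j$. So $\fa_j\oplus\R t_j$ defines a local subsystem $\cN_j$ on $Y^0$, and this subsystem is $F$-invariant. For $s\in W$, the subsystem $s_*\cN_j$ is also $F$-invariant, since $F$ commutes with $s$. Its stalk at $\tilde a$ is thus $\Lambda_*$-stable, and so is the sum of its intersections with $\fa$ and $\ft$. This stalk meets $\ft$ in $\R t_j$ and projects onto $\fa_j$ modulo $\ft$. Hence $s_*\cN_j=\cN_j$.
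\end{proof}

Each $t_j$ preserves $R_1^W=V^*$. It is therefore a linear vector field on $V$, that is, an endomorphism of $V$. It is diagonalizable with imaginary eigenvalues.

\begin{lemma}\label{linear}
Let $p=\dim_\C\fa_j$. At a general point of $V$, the values of $\cN_j$ span over $\C$ a subspace $V_j$ of dimension $p+1$ that does not depend on the point. After multiplying $t_j$ by a real number, $t_j=iP_j$, where $P_j$ is a projection onto $V_j$.
\end{lemma}
\begin{proof}
Take a complex basis $\xi_1,\dots,\xi_p$ of $\fa_j$ and the dual basis $\alpha_1,\dots,\alpha_p$ of $\cA_j$. Put
\[
\Omega=\alpha_1\wedge\dots\wedge\alpha_p,\qquad\Pi=\xi_1\wedge\dots\wedge\xi_p\wedge t_j,\qquad\Theta=\Omega\otimes\Pi .
\]
The monodromy of $\xi_l$ lies in $\R t_j$, so these tensors are single-valued and holomorphic on the smooth part of $\widehat Y$. For $\xi\in\fa_j$, the field $I\xi-i\xi$ is the product of $t_j$ and a holomorphic function. Hence $\cN_j$ lies in the complex distribution spanned by $\xi_1,\dots,\xi_p,t_j$, and $\Theta$ does not depend on the basis. By Lemma \ref{blocks}, $\Theta$ is $W$-invariant. Contracting $\Omega$ with $\Pi$ gives $t_j$, so $\Theta\neq0$.

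We claim that $\Theta$ descends to a holomorphic tensor on $V$. By Hartogs' theorem it suffices to check this at a general point of a ramification divisor $\widehat E$. Let $s$ generate the cyclic group fixing $\widehat E$ pointwise, and let $e$ be its order. In the coordinates above, $\epsilon$ is a primitive $e$-th root of unity, and $(x_1^e,x_2,\dots,x_{k+1})$ are coordinates on $V$. Invariant holomorphic forms and polyvectors descend holomorphically. This proves the claim if $s$ is trivial on $\fa_j$.

Otherwise Lemma \ref{refl} gives $s^*\Omega=\epsilon\Omega$, and so $s^*\Pi=\epsilon^{-1}\Pi$. The form $x_1^{e-1}\Omega$ is invariant and descends. Write $\Pi=\partial_1\wedge\Pi'+\Pi''$, where $\Pi',\Pi''$ do not involve $\partial_1$. The coefficients of $\Pi'$ are invariant, and those of $\Pi''$ are $x_1^{e-1}$ times invariant holomorphic functions. Since $x_1^{1-e}\partial_1=e\,\partial/\partial(x_1^e)$, the polyvector $x_1^{1-e}\Pi$ descends holomorphically too. This proves the claim.

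Thus $\Theta$ is an entire map $V\to\bigwedge^pV^*\otimes\bigwedge^{p+1}V$. As a tensor field it is invariant under homotheties, so this map is linear. Its values have rank at most one. As $\C[V]$ is factorial, $\Theta=\Omega_0\otimes\Pi_0$ with one factor constant and the other linear. The form $\Omega_0$ is not constant, because $p\geq1$ and its contraction with the radial field vanishes. So $\Pi_0$ is constant. It is decomposable and defines the subspace $V_j$.

The endomorphism $t_j$ is the contraction of $\Omega_0$ with $\Pi_0$, so its image lies in $V_j$. Up to a constant factor, the restriction of $\Omega_0(x)$ to $V_j$ is the contraction of a volume form of $V_j$ with $t_j(x)$. For $x\in V_j$ its contraction with $x$ vanishes, so $t_j(x)\in\C x$. Hence $t_j$ is a scalar on $V_j$. This scalar is nonzero, since $t_j$ is diagonalizable and nonzero, and it is imaginary.
\end{proof}

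\begin{proof}[Proof of Proposition \ref{split}]
Let $l\neq j$. At a general point $x$, the forms of $\cA_j$ vanish on $V_l$, and their common kernel in $V_j$ is $\C P_jx$. This line varies with $x$, since $\dim V_j\geq2$. So $V_l\cap V_j=0$. The projections commute because $\ft$ is abelian, and hence $P_lP_j=0$. With $V_0=\bigcap\ker P_j$ we obtain $V=V_0\oplus V_1\oplus\dots\oplus V_r$.

By Proposition \ref{system}(ii), $F'_*$ preserves $[\cN,\cN]$, which is the constant system $\fs=\bigoplus\R\,iP_j$. Let $e_1,\dots,e_r$ be the basis of $\fs^*$ dual to the $iP_j$. The polytope of $\fs$ acting on $\C[V]$ has vertices $e_1,\dots,e_r$, together with $0$ if $V_0\neq0$. By Lemma \ref{polytope}, there is a permutation $\sigma$ such that the $V_j$-component of $F'$ has character $d'e_{\sigma(j)}$ for $j\geq1$. This component has total degree $d'$, so it depends only on $x_{\sigma(j)}$. The $V_0$-component has character $0$, so it depends only on $x_0$. In particular $G(x)=\max_jG(x_j)$, with $G(0)=-\infty$.

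If $\sigma^m=\mathrm{id}$, the restriction of $F'^m$ to $V_j$ has Green function $G|_{V_j}$. Let $T_j$ be the corresponding Green current on $\PP(V_j)$, for $j\geq1$, and put $p=\dim\PP(V_j)$. The support of $T_j^p$ is Zariski dense. So there are $x\in V_j$ above this support and $x'\in\ker P_j$ such that $G(x')<G(x)$ and $x+x'$ is a general point of $V$.

Near $x+x'$, the fields of $\cN_j$ are tangent to $V_j+x'$ and commute with $P_j$. On this affine space, identified with $V_j$, the function $G$ coincides near $x$ with $G|_{V_j}$. So these fields project to holomorphic fields near $[x]\in\PP(V_j)$ whose flows preserve $T_j$. Since $I\xi\equiv i\xi$ modulo $t_j$, their values span the tangent space over $\R$. Therefore $T_j$ is smooth and of constant rank near $[x]$. As $[x]$ lies in the support of $T_j^p$, it is strictly positive there. We conclude by (C).
\end{proof}

\section{Proof of Theorem \ref{main}: second case}

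In this section we suppose that $\fa=0$, and prove the theorem with $V_0=V$.

\begin{lemma}\label{abelian}
We have $\fg=\ft$, and $\fg_y=\cN_y$ for $y\in J\cap X$. The local system $\cN$ on $X$ carries a locally constant norm that is multiplied by $d$ under $F_*$.
\end{lemma}
\begin{proof}
Choose generators $h_j$ of $R$, of degrees $m_j\geq1$, that are eigenvectors of $\ft$. Then $G=\max_j m_j^{-1}\log|h_j|+O(1)$ on $\widehat Y$. If no $h_j\circ\hat\varphi$ vanishes at $x\in\C^{k+1}$, it follows that
\[
\lim_{s\to+\infty}\frac1s\,u\big(\exp(-is\xi)x\big)=\max_{\chi\in\Delta}\chi(\xi)\qquad(\xi\in\ft).
\]
So the action of $K$ on $\ft$ preserves the polytope $\Delta$, and $\fk$ acts trivially on $\ft=\fn$. Proposition \ref{finite} gives $\fk=0$. The assertion about $\fg_y$ follows from Proposition \ref{system}(i). The norm $\max_{\chi\in\Delta}|\chi(\xi)|$ on $\ft$ is $W$-invariant, so it descends to $X$.
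\end{proof}

We now use the commutation relation as in \cite{DS}. Replace $F_1,F_2$ by iterates so that $F_1$ is an iterate of $F$, and so that $d_1=d_2$ if the degrees are dependent. By (A) and (D), after taking the same further iterate of both maps, they fix a point $b\in J$ that is repelling for $f_1$. The fixed points of $F_1$ in $\pi^{-1}(b)$ form a nonempty finite set that $F_2$ maps to itself. Iterating again, we obtain a common fixed point $\hat b$.

Let $\varphi_b$, $\Lambda_1$, $\cK_b$ and $K_b$ be the objects of Section 2 for $F_1$ at $\hat b$. The germ $\Lambda_2=\varphi_b^{-1}\circ F_2\circ\varphi_b$ commutes with $\Lambda_1$. By (E) it is a graded polynomial map. As it is open, $\Lambda_2^*$ is injective, hence bijective, on the polynomials of each weight. So $\Lambda_2$ is an automorphism. By analytic continuation $F_2\circ\varphi_b=\varphi_b\circ\Lambda_2$ everywhere. Thus $\Lambda_i\in\cK_b$ and $\tau(\Lambda_i)=d_i$.

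\begin{proposition}
If the degrees are dependent, then $F_1$ and $F_2$ have a common iterate.
\end{proposition}
\begin{proof}
The element $\Lambda_1^{-1}\Lambda_2$ lies in the compact group $K_b$. If it has finite order $m$, then $F_1^m=F_2^m$. Otherwise it generates a dense subgroup of a compact Lie group of positive dimension, which commutes with $\Lambda_1$. This gives a symmetry $\kappa\neq0$ over a ball $B$ centred at $b$, with $F_{1*}\kappa=\kappa$ near $b$.

The ball $B$ meets $J\cap X$, and at such points $\kappa$ belongs to $\cN$ by Lemma \ref{abelian}. By analytic continuation $\kappa$ is a section of $\cN$ over the connected set $B\cap X$. Its norm is therefore a positive constant. But $F_{1*}$ multiplies norms by $d_1$, a contradiction.
\end{proof}

\begin{proposition}
If the degrees are independent, then the original pair $(F_1,F_2)$ is of monomial type.
\end{proposition}
\begin{proof}
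For a local section $\sigma$ of $\pi$ near $y\in\PP(V)$, use the coordinates $(z,w)\mapsto e^w\sigma(z)$. A \emph{dilation field} at $y$ is a germ $\vartheta=w\partial_w+\xi$, with $\xi$ independent of $w$, such that $(\vartheta+\bar\vartheta)G=G$. This notion does not depend on $\sigma$, and is preserved by $F_*$ at noncritical points. Two dilation fields at $y$ differ by an element of $\fg_y$.

By Lemma \ref{compact}, $\tau(\cK_b)$ is a closed subgroup of $\R_{>0}$. It contains $d_1$ and $d_2$, so it is all of $\R_{>0}$. The Lie algebra of $\cK_b$ therefore contains a dilation field at $b$. Since $S$ accumulates at $b$, there is also one at $a$.

The dilation fields at $a$ form an affine space under $\ft$, on which $\Lambda_*$ acts with linear part $d$. So one of them, say $\vartheta$, is fixed by $\Lambda_*$. By (E) it has weight $0$. Thus it vanishes at $0$, and by $\Lambda$-invariance its flow lies in $\cK$. Since $\tau$ is proper, the maps $\Lambda^m\exp(t\vartheta)$ with $0\leq t+m\log d\leq\log d$ stay in a compact set. Hence $\exp(t\vartheta)\to0$ locally uniformly as $t\to-\infty$.

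Above $a$ we have $\vartheta=w\partial_w$, and $\partial_w\in\ft_\C$. So above $a$ every dilation field takes its values in the complex span of $\ft$. Transporting by iterates of $F$, we see that the same holds above every point of $S\cap U$. As in Step 1 of Proposition \ref{finite}, $\vartheta$ is then everywhere tangent to the foliation by $N_\C$-orbits, which is nonsingular. A first integral of this foliation near $0$ is constant along the trajectories of $\vartheta$, and these tend to $0$. So it is constant, and the orbits are open.

Let $\mathbb T$ be the Zariski closure of $\exp\ft$ in the group of graded automorphisms of $R$. It is an algebraic torus that acts faithfully on the normal variety $Z=\operatorname{Spec}R$, with an open orbit. So $Z$ is toric, and $\mathbb T$ has dimension $k+1$ and Lie algebra $\ft_\C$. We have $Z/W=V$.

Let $\Phi$ be an element of $W$, or a lift to $Z$ of one of the original maps $F_1,F_2$. It induces an automorphism $\theta$ of $\ft_\C$. Choose $x$ such that $x$ and $\Phi(x)$ lie in the open orbit. Then $\Phi(\exp(\xi)x)=\exp(\theta\xi)\Phi(x)$ for all $\xi\in\ft_\C$. Since $\mathbb T$ acts freely on the open orbit, $\theta$ integrates to an endomorphism of $\mathbb T$, and $\Phi$ has the form required in Example 2.
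\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{poly}]
Identify $\C^k$ with $\{\ell=1\}\subset V$, where $\ell$ is a linear form. The homogenizations $F_i$ of the $f_i$ commute and satisfy $\ell\circ F_i=\ell^{d_i}$. Apply Theorem \ref{main}, and write $\ell=\sum_j\ell_j(x_j)$. Let $F$ be an iterate of $F_1$, of degree $d$, that preserves every $V_j$. The polynomial $\ell\circ F=\ell^d$ has no monomial involving two different summands, so only one $\ell_j$ is nonzero.

If $j\geq1$, the Latt\`es map on $\PP(V_j)$ is polynomial in the chart $\ell_j\neq0$, and its equilibrium measure has compact support in that chart. This is impossible, since that measure is the image of the Haar measure of a torus and has full support. So $j=0$, and
\[
\{\ell=1\}=\{x_0\in V_0:\ell_0(x_0)=1\}\times V_1\times\dots\times V_r .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{nolin}]
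Apply Theorem \ref{main} to commuting lifts. By (\ref{disj}) and (a), we have $r\geq1$. The subspace $\PP(V_1)$ is totally invariant under an iterate of $f_1$, so $V=V_1$.
\end{proof}

\end{document}
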